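# The Graham–Häggkvist conjecture for Cayley graphs without involutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Graham and Häggkvist conjectured that every tree with $n$ edges decomposes every $2n$-regular graph. We prove this, for all $n$ above an absolute constant, for every Cayley graph whose connection set contains no involution. There is no restriction on the tree, the group or the density. In particular, the conjecture holds for all circulant graphs of large even degree, and for all Cayley graphs of odd order and large degree.

## 1. Introduction

A tree $T$ *decomposes* a graph if the edges of the graph can be partitioned into copies of $T$. Graham and Häggkvist (see [8]) conjectured that every tree with $n$ edges decomposes every $2n$-regular graph. The case of $K_{2n+1}$ is Ringel's conjecture.

**Previous results.** Montgomery, Pokrovskiy and Sudakov [13] proved Ringel's conjecture for large $n$, in the cyclic form conjectured by Kotzig. Keevash and Staden [9] proved the Graham–Häggkvist conjecture for large dense quasirandom graphs.

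For $K_{2n,2n}$, it was proved for trees with at least $(n+1)/2$ leaves [8] and for almost all trees [5]. The preprint [4] claims the complete and complete bipartite cases, although the later paper [14] lists the problem for $K_{n,n}$ as open.

At the sparse end, the conjecture is known when the girth exceeds the diameter of $T$, and for products of cycles [17]. Decompositions of Cayley graphs into arbitrary trees were known under minimality or independence conditions on the generators [6, 7]. For arbitrary generators, Kuang and Wang [10, 11] recently proved that every Cayley digraph with $n\ge n_0$ generators contains a rainbow directed path with $n-1$ edges.

**The new result.** Let $\Gamma$ be a finite group, and let $S\subseteq\Gamma$ satisfy $S\cap S^{-1}=\emptyset$. Let $\mathrm{Cay}(S)$ be the graph on $\Gamma$ with an edge $\{x,xc\}$ of *colour* $c$ for all $x\in\Gamma$ and $c\in S$. It is $2|S|$-regular. These are exactly the Cayley graphs whose connection set contains no involution. A subgraph is *rainbow* if its edges have distinct colours.

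**Theorem 1.** *There is an absolute constant $n_0$ such that, if $|S|=n\ge n_0$, then $\mathrm{Cay}(S)$ contains a rainbow copy of every tree with $n$ edges.*

Left multiplication acts regularly on the edges of each colour, so the translates of this copy partition the edges.

**Corollary 2.** *For $n\ge n_0$, every tree with $n$ edges decomposes every $2n$-regular Cayley graph whose connection set contains no involution.*

This covers every $2n$-regular circulant graph, since a cyclic group has at most one involution and including it makes the degree odd. It therefore covers $K_{2n,2n}$ and all $2n$-regular complete multipartite graphs. The case $\Gamma=\mathbb Z_{2n+1}$ is the theorem of [13], which we do not use. We do not settle the conjecture for general regular graphs, or its variant for $n$-regular bipartite graphs.

**Method.** We start from the key idea of Kuang and Wang [10], which builds on Bedert and Kravitz [3]. They set aside a small dissociated set of colours, whose rainbow walks cannot close up. They control collisions with the other colours by an $\ell^2$ estimate that does not depend on the order of the group. Their dissociated set must have size about $(\log n)^2/\log\log n$, and such a set need not exist.

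We combine this idea with iterative absorption [2]. We embed the tree in pieces of decreasing size. Each piece exhausts its own colours and borrows a few from the next piece. The final reservoir is so small that a random choice has all the dissociativity we need, in every group.

As in [13], different tasks use different random sets of vertices and colours. Most edges are embedded by an online form of Rödl's nibble [16], with a coupling in the spirit of soft local times [15]. Large stars are placed by averaging.

## 2. Preliminaries

Throughout, $n$ is large, implicit constants are absolute, and $K=1000$. For $C\subseteq S$ put $C^\pm=C\cup C^{-1}$. Both $c$ and $c^{-1}$ are said to have colour $c$. We use two standard results.

* *Bounded differences* [12]. If $Y$ depends on $N$ independent variables, each of which changes it by at most $b$, then $\mathbb P(|Y-\mathbb EY|\ge z)\le2\exp(-2z^2/(Nb^2))$.
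* *Local lemma* [1]. Consider finitely many events determined by independent variables. Suppose that numbers $x_E\in[0,1)$ satisfy $\mathbb P(E)\le x_E\prod(1-x_{E'})$, where $E'$ ranges over the other events sharing a variable with $E$. Then some outcome avoids all the events.

We write $*$ for convolution on $\Gamma$ and $\|\cdot\|$ for the $\ell^2$ norm, both with counting measure. Suppose that $f,\nu$ are real and $\nu(g^{-1})=\nu(g)$ for all $g$. Then $\|f*\nu\|^2=\langle f,f*\nu*\nu\rangle$, and similarly on the other side. Hence
$$\|f*\nu\|^2,\ \|\nu*f\|^2\ \le\ \|f\|_1\,\|f\|\,\|\nu*\nu\|.\tag{1}$$

**Lemma 3.** *Let $C\subseteq S$, $m\ge1$ and $q|C|\le2m$. Let $B$ contain each element of $C$ independently with probability $q$, or let $B$ be a uniform subset of $C$ of size $q|C|$. Then $\nu=1_{B^\pm}-q1_{C^\pm}$ satisfies $\mathbb E\|\nu*\nu\|^2=O(m^2)$.*

*Proof.* We have $\|\nu*\nu\|^2=\sum_{a_1a_2a_3a_4=1}\prod_j\nu(a_j)$. In the independent model, a term has mean zero if some colour occurs in it exactly once. The other terms contribute $O(q|C|+q^2|C|^2)$.

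The quantity $\|\nu*\nu\|^{1/2}$ is the normalised Schatten 4-norm of convolution by $\nu$. So it obeys the triangle inequality and is at most $\|\nu\|_1$. The uniform model arises from the independent one by adding or deleting $N$ random elements, where $\mathbb EN^4=O(m^2)$. ∎

## 3. Cutting the tree

A *branch* at $v$ is a component of $T-v$ together with its edge to $v$. Sizes count edges. In a rooted tree, a *pendant piece* is a union of downward branches at one vertex, called its *top*.

A rooted tree with at least $M$ edges has a pendant piece of size in $[M,2M]$. To find it, take a lowest vertex with at least $M$ edges below it and add its branches one at a time.

### 3.1 The pieces

Put $\varphi(d)=d(\log d)^{2K}$. There are three cases.

**Case A:** the maximum degree of $T$ is at least $n/(\log n)^{5K}$. Call this degree $D$, and root $T$ at a vertex $u$ of degree $D$. The $D$ branches at $u$ form the *bush*.

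Otherwise, let $D$ be the largest integer such that $D=2$ or some vertex has $D$ branches of total size at most $\varphi(D)$. Then
$$\text{if $d$ branches at one vertex have total size at most $M$, then $d\le D$ or $\varphi(d)<M$.}\tag{2}$$

**Case B:** $D\ge(\log n)^{1/10}$. Root $T$ at a vertex $u$ with $D$ such branches. They form the bush.

**Case C:** $D<(\log n)^{1/10}$.

We partition the edges of $T$ into $T_1,\dots,T_k,T_*$, constructing these pieces in reverse order. Put $m_i=e(T_i)$. The piece $T_*$ is a union of branches at the root $u$. It consists of $\ell=m_{k+1}$ *terminal* edges and a subtree $T_0$ containing $u$.

In Case C, let $T_*$ be a pendant piece, for any root, of size between $\lceil(\log n)^{1/5}\rceil$ and twice that. Re-root $T$ at its top $u$. All edges of $T_*$ are terminal, and we put $h=k+1$.

In Cases A and B, put $\Lambda=\lceil(\log D)^{100K}\rceil$ and $\ell=\Lambda^{2K}$. List the branches of the bush by increasing size. The first half of them have size at most $\Lambda^{0.06}$. Let $T_*$ consist of the first $\ell$ branches, with one leaf edge of each declared terminal.

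Form $T_k,T_{k-1},\dots$ from the next branches in the list, with $100m_{i+1}\le m_i\le200m_{i+1}$. Stop at the first piece of size at least $D\Lambda^{-0.9}$, and call it $T_{h+1}$. This uses $O(D\Lambda^{-0.9})$ branches.

* In Case A, put $h=1$ and let $T_1$ be the rest of $T$. Here $n\le D\Lambda^{0.06}$.
* In Case B, take a pendant piece $T'$ outside the bush, of size between $\varphi(D)/3$ and $\varphi(D)$. Let $T_h$ consist of $T'$ and the rest of the bush. Here $m_h\le D\Lambda^{0.06}$ and $m_h\le2n/(\log n)^{3K}$.

In Cases B and C, continue removing pendant pieces with $100m_{i+1}\le m_i\le200m_{i+1}$ while more than $10^5m_{i+1}$ edges remain. The remainder is $T_1$.

Each union $T_0\cup\dots\cup T_i$ is a tree. Each $T_i$ is connected, except that $T_h$ may have two components in Case B.

Put $\lambda_i=\lceil\log m_i\rceil$ for $i<h$, and $\lambda_i=\Lambda$ for $h\le i\le k$. For $1\le i\le k$ we then have
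$$100m_{i+1}\le m_i\le\lambda_im_{i+1},\qquad \log m_i\le\lambda_i\le(\log n)^{O(1)},\qquad m_i\ge\max\{\lambda_i^{2K},(\log\log n)^{10}\}.\tag{3}$$
Whenever $i$ is fixed, we write
$$m=m_i,\qquad\lambda=\lambda_i,\qquad s=m\lambda^{-6},\qquad\Delta=m\lambda^{-K}.$$
Children, ancestors and descendants then refer to the rooted forest $T_i$. A vertex is *heavy* if it has more than $\Delta$ children. It is *light* if it has between $1$ and $\Delta$ children.

**Lemma 4.** *For $i<h$ no vertex is heavy. For $i>h$ the only heavy vertex is $u$. In $T_h$ (Cases A and B), $u$ is heavy and has at least $(1-O(\Lambda^{-0.9}))D$ children, and every other vertex has at most $D$ children.*

*Proof.* Let $i<h$, and let a vertex have $d$ children. The corresponding branches of $T$ lie in $T_i\cup\dots\cup T_k$, so their total size is at most $2m$. Also $\varphi(D)\le m$. By (2), $\varphi(d)\le2m<\varphi(\Delta)$.

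The statements about $u$ and about $i>h$ follow from the construction. The last bound is clear in Case A. In Case B it follows from (2), because the bush and $T'$ each have size at most $\varphi(D)$. ∎

### 3.2 Three types of edge

Fix $i$. A *spine* vertex is a heavy vertex or an ancestor of one. List the light vertices with the non-spine vertices first, ordering each of the two groups by decreasing depth. Let $L$ be the shortest initial segment with at least $s$ children in total, or the whole list if there is no such segment. Every light descendant of a vertex of $L$ lies in $L$.

An edge of $T_i$ is *special* if it meets $L$, or its lower end is heavy, or it joins $u$ to a spine vertex. Any other edge is *heavy* if its upper end is heavy, and *ordinary* otherwise.

Let $b_i$ and $t_i$ count the special and ordinary edges. There are at most $\lambda^K\le\sqrt m$ heavy vertices, so $b_i\le3s$. In $T_h$, the number $D_u$ of heavy edges at $u$ therefore satisfies
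$$D_u\ge(1-O(\Lambda^{-0.9}))D.\tag{4}$$

If $t_i>0$, then $L$ has at least $s$ children. Ignore the at most two tops of $T_i$, split the rest of $L$ by parity of depth, and let $L'$ be the part with more children. The edges from vertices of $L'$ to their non-heavy children are called *slots*. There are at least $s/3$ slots, and no slot enters a vertex of $L'$. If $t_i=0$, put $L'=\emptyset$.

**Lemma 5.** *The edges of $T_i$ can be ordered so that each edge follows the edges above it, and:*

1. *the ordinary edges precede all edges meeting $L$;*
2. *the heavy edges at $u$ follow all other heavy edges;*
3. *the heavy edges at any other heavy vertex come immediately after the edge entering it, or at the very start if it is a top;*
4. *the slots at a vertex of $L'$ come immediately after the edge entering it.*

*Proof.* No ordinary edge lies below a vertex of $L$. Suppose first that $L$ contains no spine vertex. Begin with the edges entering spine vertices and the heavy edges not at $u$. Then take the heavy edges at $u$, then the remaining ordinary edges, and then the rest.

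Otherwise $L$ contains every non-spine light vertex. So nothing in $T_i$ lies below the heavy edges at $u$, and we put these edges last. Among the other edges, begin with those that neither meet $L$ nor lie below it.

The blocks in parts 3 and 4 are disjoint, and each lies within one of the groups just described. So they can be kept consecutive. ∎

## 4. The colours and the dissociated reservoir

Put $b_0=b_{k+1}=0$. Cut a uniformly random ordering of $S$ into sets $C_0,\dots,C_{k+1}$ with
$$|C_0|=e(T_0),\qquad |C_i|=m_i-b_i+b_{i-1}=(1+o(1))m_i\quad(i\ge1).$$
The *reservoir* is $X=C_{k+1}$. Let $B_1$ consist of the first $t_1$ colours of $C_1$, and let $B_i=C_i$ for $i\ge2$. Put
$$\nu_i=1_{B_i^\pm}-\frac{|B_i|}{n}1_{S^\pm}.$$

Assign the colours of $C_0$, in order, to the edges of $T_0$. Map each vertex of $T_0$ to the product of the colours on the path from $u$, which we call its *address*. Let $Q_0$ be the image of $T_0$. Define a protected set $Q\supseteq Q_0$ as follows.

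* In Case C, $Q$ consists of all products of at most $\ell$ elements of $X^\pm$.
* In Cases A and B, $Q$ consists of $Q_0$ and the pairs $\{xc,xc^{-1}\}$, where $c\in X$ and $x$ is the image of the upper end of a terminal edge. The two members of such a pair are *twins*.

In every case $Q$ is described by $n^{o(1)}$ words. In Cases A and B, $|Q|\le\Lambda^{O(1)}$.

**Lemma 6.** *The ordering can be chosen so that the following hold.*

* **(C1)** *$\|\nu_i*\nu_i\|\le m_i\log m_i$ for $1\le i\le k+1$.*
* **(C2)** *Let $x\in\Gamma$, and let $g=1$, or let $g\in C_{i-1}^\pm$ with $i\ge2$. Then $|xC_i^\pm g\cap Q|\le\sqrt{m_i}$ for $1\le i\le k$. For $i=k+1$, the same holds with $Q_0$ in place of $Q$.*
* **(C3)** *Consider a product of at most $\sqrt{\log n}$ factors, each an address, a colour of $C_k\cup X$, or the inverse of one of these. If some colour occurs exactly once in the resulting word, then the product is not $1$.*

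*Proof.* By Lemma 3 and Markov's inequality, (C1) fails with probability $O(\sum_i(\log m_i)^{-2})=o(1)$.

Fix a word in at most $n/2$ positions of the ordering, in which some position occurs exactly once. Expose the other positions. At most one value of the remaining position makes the word equal to $1$, so this has probability at most $2/n$. Property (C3) concerns only $n^{o(1)}$ words, so it holds with probability $1-o(1)$.

Property (C2) is trivial if $m_i\ge n^{1/20}$. Otherwise, suppose that $xag=q$ and $xa'g=q'$ lie in the set in question, where $a,a'\in C_i^\pm$ have different colours. Then $g^{-1}a^{-1}a'g=q^{-1}q'$, and the colour of $a$ occurs exactly once in this relation. There are at most $n^{1/4}$ such relations, so with probability $1-o(1)$ none holds. The intersections then have size at most $2$. ∎

Fix such an ordering. By (C3), $T_0$ is embedded injectively, and the twin pairs are disjoint from each other and from $Q_0$.

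For $h\le i\le k$, call $c\in C_i$ *bad* if $c$ or $c^{-1}$ lies in $Q$. By (C2), $C_i$ has at most $\sqrt m$ bad colours. It also has at most $t_i$ bad colours, as we now check.

If every branch of $T_*$ is a single edge, then $Q=\{1\}\cup X^\pm$ and no colour is bad. Otherwise $T_i$ contains at least $m\Lambda^{-0.06}/3$ bush branches of size between $2$ and $\Lambda^{0.06}$. Each has an edge with a light upper end, so $t_i\ge m/\Lambda\ge\sqrt m$.

Fix a set $C_1^{\rm ord}\subseteq C_1$ of size $t_1$, obtained from $B_1$ by swapping in any bad colours of $C_1$. In Case A, also fix a set $C^\circ\subseteq C_1\setminus C_1^{\rm ord}$ of size $\lfloor D/100\rfloor$.

## 5. Labelling the vertices

For $1\le i\le k$ put
$$r_i=\lambda_i^{-2},\qquad p_i=\frac{|B_i|}{2n}+r_i,\qquad\text{and let}\quad\beta=\sum_{i=1}^k(p_i+r_i).$$
Always $\beta\le\frac12+o(1)$. In Case B, $\beta-p_1\le0.01$. In Case A, by (4),
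$$\beta\le\frac{t_1}{2n}+O(\Lambda^{-0.9})\le\frac12-\frac D{3n}.\tag{5}$$

For $c\in C_h\cup\dots\cup C_k$, call the vertices $c$ and $c^{-1}$ *partners*. There are no partners in Case C. We choose disjoint sets $V_1,R_1,\dots,V_k,R_k\subseteq\Gamma$, whose elements are called *labelled*, and a further set $G$.

* A vertex without a partner joins $V_i$ with probability $p_i$ and $R_i$ with probability $r_i$.
* In each pair of partners $\{c,c^{-1}\}$, a uniformly random member $\rho(c)$ stays unlabelled. We call it the *pad* of $c$. The other member is labelled with twice the probabilities above, except that in Case B it never joins $V_1$.
* Each unlabelled vertex that is not a pad joins $G$ with probability $1/100$.

The choices for different pairs and unpaired vertices are independent.

For fixed $i$, write $A=C_i^\pm$, $A'=C_{i+1}^\pm$, $p=p_i$ and $r=r_i$. Note that $|A'|\ge m/\lambda$. For $x\in\Gamma$ put
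$$\Omega_x=xA'\cap R_i,\qquad\phi_x=1_{\Omega_x}-r1_{xA'}.$$
Two vertices are *close* if their distance in $\mathrm{Cay}(C_i\cup C_{i+1})$ is at most $m\lambda^{-300}$. Consider the following quantities, for all $i$ and $x$.

* **(S1)** $\sum_{a\in A}(1_{V_i}(xa)-p)(1_{V_i}(x'a)-p)$, for each $x'\ne x$ close to $x$.
* **(S2)** $\sum_y\phi_x(y)\phi_x(yg)$, for each $g\in AA\setminus\{1\}$.
* **(S3)** $|\Omega_x|$, and the number of unlabelled non-pad vertices in $xA$.
* **(S4)** For each $c\in A$ and each of the following properties, the number of $y\in\Omega_x$ with that property:
  * one of $yc,yc^{-1}$ lies in $R_i$;
  * $yc$ is labelled;
  * both $yc$ and $yc^{-1}$ are labelled;
  * $yc\in G$;
  * in Case A, $yc\in\rho(C^\circ)$ and $yc^{-1}\notin G$.

**Lemma 7.** *In some outcome, each of these quantities is within $m_i\lambda_i^{-130}$ of its mean.*

*Proof.* Each quantity depends on $O(m)$ independent choices, and each choice changes it by $O(1)$. So its bad event has probability $\exp(-\Omega(m\lambda^{-260}))$. Each choice affects at most
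$$(3m)^{m\lambda^{-300}+O(1)}\le\exp(2m\lambda^{-299})$$
quantities with index $i$.

Put $\sigma=\exp(-(\log\log n)^2)$, which is $o(\lambda_i^{-260})$ for every $i$. If a bad event $E$ depends on $N_E$ choices, put $x_E=\mathbb P(E)e^{2\sigma N_E}$. By (3), the sum of $x_E$ over the events involving any one choice is at most $\sum_ie^{-\sqrt{m_i}}\le\sigma$. The product in the local lemma is therefore at least $e^{-2\sigma N_E}$, as required. ∎

Fix this outcome. It has the following properties.

**(V1)** *The sums (S1) and (S2) are at most $2m\lambda^{-130}$.* Indeed, two distinct vertices are either independent or never both labelled, so each term has nonpositive mean. The only exception is (S1) for $i=1$ in Case B. There the paired vertices contribute $O(m_h)=o(m\lambda^{-130})$.

**(V2)** *For all $x\in\Gamma$ and $c\in C_i$, at least $r^2|A'|/2$ vertices $y\in\Omega_x$ have one of $yc,yc^{-1}$ in $R_i$.* Indeed, $yc\ne yc^{-1}$, so one of them is not the partner of $y$. The mean is thus at least $r^2|A'|$.

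**(V3)** *In Case B, with $i=h$, each set $xA$ contains at least $m/2$ unlabelled non-pad vertices.* Indeed, each vertex has this property with probability at least $0.48$.

The next lemma will be used to place the centres of large stars.

**Lemma 8.** *In Case A or B, let $i=h$, let $x\in\Gamma$, and let $H\subseteq C_h$ have size at least $m/\Lambda$. Choose $y\in\Omega_x$ and $c\in H^\pm$ uniformly and independently. Up to additive errors $O(1/\Lambda)$:*

1. *$\mathbb P(yc\in Z)\le|Z|/2n$ for every set $Z$ of size $O(m)$;*
2. *$\mathbb P(yc\text{ is labelled})\le\beta$, $\ \mathbb P(yc,yc^{-1}\text{ are both labelled})\le\beta^2$, and $\mathbb P(yc\in G)\le1/100$;*
3. *in Case A, $\mathbb P(yc\in\rho(C^\circ),\ yc^{-1}\notin G)\le(1-\gamma)|C^\circ|/2n$, where $\gamma=(\frac12-\beta)/100$.*

*Proof.* The number of pairs $(y,c)$ is $(1+O(\Lambda^{-100}))\,2r|A'||H|\ge m^2\Lambda^{-4}$. The number with $yc\in Z$ is $\langle1_{\Omega_x}*1_{H^\pm},1_Z\rangle$. Write
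$$1_{\Omega_x}=\frac{r|A'|}{2n}1_{xS^\pm}+r\,1_{\{x\}}*\nu_{h+1}+\phi_x.$$
The first term contributes at most $2r|A'||H|\cdot|Z|/2n$. By (1) and (C1), $\|\nu_{h+1}*1_{H^\pm}\|^2=O(\Lambda m^{5/2})$. By (V1),
$$\|\phi_x*1_{H^\pm}\|^2=\sum_{c,c'\in H^\pm}\sum_y\phi_x(y)\phi_x(ycc'^{-1})=O(m^3\Lambda^{-130}).$$
By Cauchy–Schwarz, the other two terms contribute $O(m^2\Lambda^{-65})$. This proves part 1. Omitting $\phi_x$ gives the same bound when $y$ is uniform in $xA'$.

For parts 2 and 3, it suffices by Lemma 7 to bound the means of the counts (S4), summed over $c\in H^\pm$. Let $y\in xA'$. Unless $c=y^{\pm2}$, the event $y\in R_h$ is independent of the choices at $yc$ and $yc^{-1}$. The exceptions account for only $O(m)$ pairs. This gives part 2.

In Case A, each vertex of $(C^\circ)^\pm$ is a pad with probability $1/2$. Given this, any other vertex lies in $G$ with probability at least $\gamma$. Now apply the bound for $y$ uniform in $xA'$, with $Z=(C^\circ)^\pm$. This gives part 3. ∎

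## 6. An online embedding lemma

Fix $i$ and a set $C\subseteq B_i$ of size $t\le m$. Put $V=V_i\setminus Q$.

An opponent makes $t$ *requests*, one at a time. Each request is a vertex $x$, determined by our previous answers. We may *reject* it. Alternatively we may *serve* it by choosing $a\in C^\pm$ with $xa\in V$, provided that neither the colour of $a$ nor the vertex $xa$ has been used.

**Lemma 9.** *Suppose that, as long as at most $m\lambda^{-7}$ requests have been rejected, the opponent's rule is defined and has these properties:*

* *no vertex is requested more than $\Delta$ times;*
* *the requested vertices can be split into $O(\lambda^{300})$ classes of pairwise close vertices.*

*Then we can answer all requests with at most $m\lambda^{-7}$ rejections.*

*Proof.* Suppose not. Then $t>m\lambda^{-7}$. Put
$$\varepsilon=\lambda^{-8},\qquad\delta=\varepsilon^2,\qquad\tau=\delta t,\qquad q_j=1-j\delta.$$
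We run a continuous-time process in rounds $0\le j<(1-\varepsilon)/\delta$, each of duration $\tau$.

**The process.** Give the vertices $y\in V$ independent exponential variables $\xi_y$ of mean $1$. Round $j$ uses the vertex pool
$$W_j=\{y\in V:\xi_y>-\log q_j\}$$
and a colour pool $C^j$, where $C^0=C$. In this round write
$$q=q_j,\qquad\eta=\log(q_j/q_{j+1})\ge\delta/q,\qquad\mu=2pq\tau,\qquad\kappa=\frac{(1-\varepsilon)\delta}{q\mu}.$$

An *option* for the current request $x$ is an element $a\in(C^j)^\pm$ with $xa\in W_j$. Its two *resources* are its colour and the vertex $xa$. Every resource starts the round with charge $0$. An option is *active* if both its resources are unused and have charge less than $\eta$. Each active option charges both its resources at rate $\kappa$.

When the charge of a vertex $y$ reaches $\xi_y+\log q$, the option leading to $y$ serves the request. Such a vertex does not belong to $W_{j+1}$. A request that has been current for time $1/\varepsilon$ is rejected. In both cases the next request becomes current at once.

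At the end of the round, each unused colour of $C^j$ with charge $z$ is retained independently with probability $e^{z-\eta}$. The retained colours form $C^{j+1}$.

At most $\varepsilon t$ requests are rejected during the process. By our supposition, the requests therefore never run out.

By memorylessness, each active option serves the request at rate $\kappa$. Hence, for $I\subseteq C^j$, the quantity
$$1[\text{no colour of $I$ has been used}]\cdot\exp(\text{total charge of }I)$$
is a bounded martingale during the round. So $I\subseteq C^{j+1}$ with conditional probability exactly $e^{-\eta|I|}$. By induction, $C^j$ contains each colour of $C$ independently with probability $q_j$. We will not need any independence between $C^j$ and $W_j$.

**The loads.** Fix a round, and let $P(x)$ be the time spent in it on requests at $x$. Then
$$\|P\|_1=\tau\le m,\qquad\|P\|^2\le\tau\Delta/\varepsilon\le m^2\lambda^{8-K}.$$
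Define the *loads* of colours and vertices by
$$M(c)=\sum_xP(x)\bigl(1_{W_j}(xc)+1_{W_j}(xc^{-1})\bigr),\qquad M'(y)=(P*1_{(C^j)^\pm})(y).$$
For a resource in the pools, the load is the total time for which options containing it are present. We claim that
$$\Sigma=\sum_{c\in C}(M(c)-\mu)^2+\sum_y(M'(y)-\mu)_+^2\quad\text{satisfies}\quad\mathbb E\Sigma=O(m^3\lambda^{-130}).\tag{6}$$

For the vertices, put $\nu=1_{(C^j)^\pm}-q1_{C^\pm}$. Since $C\subseteq B_i$ and $|B_i|/n\le2p$, we have
$$1_{(C^j)^\pm}\le\nu+q\nu_i+2pq\,1_{S^\pm}.$$
Thus $M'\le\mu+P*\nu+qP*\nu_i$. By (1), Lemma 3 and (C1), the second sum in (6) has mean $O(m^3\lambda^{5-K/2})$.

For the colours, write $1_{W_j}-pq=\psi+q(1_V-p)$, where $\psi=1_{W_j}-q1_V$. For $f=1_V-p$ and for $f=\psi$, it suffices to bound
$$\sum_{a\in A}\Bigl(\sum_xP(x)f(xa)\Bigr)^2=\sum_{x,x'}P(x)P(x')g_f(x,x'),\tag{7}$$
where $g_f(x,x')=\sum_{a\in A}f(xa)f(x'a)$. In both cases $g_f(x,x)=O(m)$.

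Let $f=1_V-p$. By (V1) and (C2), $g_f(x,x')\le3m\lambda^{-130}$ for distinct close vertices. Apply this within each class of requested vertices, and combine the classes by the triangle inequality in $\ell^2(A)$. Then (7) is
$$O\bigl(\lambda^{300}m\|P\|^2+m\lambda^{-130}\|P\|_1^2\bigr)=O(m^3\lambda^{-130}).$$

Let $f=\psi$. We can run the process while revealing the variables $\xi_y$, $y\in xA$, only when $x$ is requested. Just before revealing them, append to a list all vertices of $xAA$ that are not yet listed. The list has $O(m^3)$ entries and contains all requested vertices.

At the moment when $x'$ is listed, no variable in $x'A$ has been revealed. So for every earlier entry $x$, the conditional mean of $g_\psi(x,x')$ is zero. By bounded differences, $g_\psi(x,x')$ exceeds $m^{2/3}$ with conditional probability $e^{-\Omega(m^{1/3})}$. A union bound over pairs of positions in the list shows that (7) has mean $O(m^3\lambda^{8-K}+m^{8/3})$. This proves (6).

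**Counting served requests.** The total time of all options in the round is
$$\sum_{c\in C^j}M(c)\ge|C^j|\mu-\sqrt{t\Sigma}.$$
Call a resource *overloaded* if its load exceeds $(1+\varepsilon)\mu$. The overloaded resources have total load at most $2\Sigma/(\varepsilon^2\mu)$.

We have $q\ge\varepsilon$, so $\mu\ge m\lambda^{-33}$ and $\varepsilon qt\mu\ge m^2\lambda^{-56}$. By (6), both $\sqrt{t\Sigma}$ and $2\Sigma/(\varepsilon^2\mu)$ have mean $O(m^2\lambda^{-65})$. Hence the options with no overloaded resource have expected total time at least $(1-\varepsilon)qt\mu$.

A resource that is not overloaded has charge at most $\kappa(1+\varepsilon)\mu<\delta/q\le\eta$. So it deactivates an option only by being used. If $N$ requests are served in the round, this costs total time at most $2N(1+\varepsilon)\mu$. Therefore
$$\mathbb EN\ge\kappa(1-\varepsilon)qt\mu-2(\delta/q)\,\mathbb EN\ge(1-\varepsilon)^2\tau-2\varepsilon\,\mathbb EN.$$
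Thus $\mathbb EN\ge(1-4\varepsilon)\tau$. Summing over the rounds, some outcome serves at least $(1-5\varepsilon)t$ requests. Reject all those that remain. Since $5\varepsilon t\le m\lambda^{-7}$, this is a contradiction. ∎

## 7. Embedding the pieces

Starting from $T_0$, we embed $T_1,\dots,T_k$ in turn, keeping the embedding injective and rainbow. Stage $i$ will use all remaining colours of $C_i$, and otherwise only colours of $C_{i+1}$.

By induction, stage $i$ starts with $m-b_i$ unused colours of $C_i$, one for each ordinary or heavy edge. It therefore borrows exactly $b_i$ colours of $C_{i+1}$.

We follow the order in Lemma 5. At most $2m\lambda^{-7}$ ordinary edges will be *rejected*. Colours and vertices are allocated as follows.

| Edge | Colour | Lower end |
|---|---|---|
| ordinary, not rejected | $C_i$ | $V_i\setminus Q$ |
| heavy | $C_i$ | unlabelled, outside $Q$ |
| special or rejected | $C_{i+1}$, or a leftover of $C_i$ | $R_i$ |

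### 7.1 Preparation

In Case B with $i=h$, the top of $T'$ may be heavy and different from $u$. Its image is already fixed. In that event, first embed its heavy edges with unused colours of $C_h$ that are not bad, ending at unlabelled non-pad vertices outside $Q$. By (V3) and (C2), there are $m/4-o(m)$ suitable colours, and at most $D=o(m)$ are needed.

In every stage, now split the unused colours of $C_i$ into two sets. The set $C_i^{\rm ord}$ has size $t_i$ and contains all unused bad colours. The *pool* $H$ has one colour for each remaining heavy edge. For $i=1$, use the split fixed in Section 4. Colours are deleted from $H$ as they are used.

### 7.2 Special and rejected edges

For $i<k$, a vertex of $R_i$ is *free* if it is unused and lies outside $Q$. A vertex of $R_k$ is *free* if it is unused and is not the twin of a used vertex. A vertex $xa\in\Omega_x$ is *legal for $x$* if it is free and the colour of $a$ is unused.

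At most $4s$ edges are special or rejected. So by (C2), all but $O(s)$ vertices of $\Omega_x$ are legal at any time. The illegal ones form a fraction $O(\lambda^{-3})$ of $\Omega_x$.

Since $r^2|A'|\ge\lambda s$, properties (V2) and (C2) likewise give, for all $x\in\Gamma$ and $c\in C_i$,
$$\#\{y\text{ legal for }x:\ yc\text{ or }yc^{-1}\text{ is free}\}\ge r^2|A'|/3.\tag{8}$$

A special or rejected edge whose upper end is at $x$ is sent to any legal vertex for $x$, unless §7.3 or §7.5 prescribes the choice.

### 7.3 Heavy edges

Suppose that we reach the edge entering a heavy vertex $v\ne u$, and that its upper end is at $x$. By Lemma 4, $i=h$. Let $v$ have $d\le D$ heavy edges. The heavy edges at $u$ are still to come, so $|H|\ge D_u+d\ge m/\Lambda$. By (4),
$$d\le\bigl(\tfrac12+O(\Lambda^{-0.9})\bigr)|H|.\tag{9}$$

Let $Z$ consist of $Q$, the lower ends of the heavy edges embedded so far, and the pads of all colours in $H\cup C_{h+1}\cup\dots\cup C_k$. Then
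$$|Z|\le m-t_h+O(D\Lambda^{-0.9}).\tag{10}$$
A vertex is *forbidden* if it is labelled or lies in $Z$. A colour $c\in H$ is *blocked at $y$* if both $yc$ and $yc^{-1}$ are forbidden.

We will find a legal $y$ at which at least $d$ colours of $H$ are unblocked. We then put $v$ at $y$ and embed its heavy edges with $d$ of these colours, ending at non-forbidden vertices. Distinct colours give distinct ends. We use Lemma 8. Conditioning on $y$ being legal changes its probabilities by only $O(\Lambda^{-3})$.

**Case B.** Here $|Z|=o(n)$. A random colour is blocked at a random legal $y$ with probability at most $\beta^2+o(1)\le\frac14+o(1)$. By (9), some $y$ works.

**Case A.** By (5) and (10),
$$\beta+|Z|/2n\le\tfrac12+O(\Lambda^{-0.9}).\tag{11}$$
This is not quite enough when (9) is nearly tight. The sets $G$ and $C^\circ$ provide the missing margin.

Call $v$ *critical* if $d>0.45|H|$. At most one vertex is critical. Indeed, a later critical vertex would have $d'>0.8D_u$ heavy edges, and then $d>0.8(D_u+d')>D$.

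At non-critical vertices we additionally avoid the vertices of $G$ and the colours of $C^\circ$. This is possible: by Lemma 8 and (11), $yc$ is forbidden or lies in $G$ with probability at most $0.51+o(1)$. So at some legal $y$, at least $0.48|H|$ colours have a suitable end. At most $0.02|H|$ of them lie in $C^\circ$.

At the critical vertex we therefore have $\rho(C^\circ)\subseteq Z$, and every forbidden vertex of $G$ lies in $Q$. If the colour of $c\in H^\pm$ is blocked at $y$, then one of the following holds:

* $yc$ is labelled;
* $yc\in Z\setminus\rho(C^\circ)$;
* $yc\in\rho(C^\circ)$ and $yc^{-1}\notin G$;
* $yc^{-1}\in Q$.

By Lemma 8 and (11), the probability of blocking is at most
$$\frac12-\frac{\gamma|C^\circ|}{2n}+O(\Lambda^{-0.9}).$$
By (5), $\gamma|C^\circ|/2n=\Omega((D/n)^2)=\Omega(\Lambda^{-0.12})$. So at some legal $y$, at least $(\frac12+\Lambda^{-0.2})|H|$ colours are unblocked. By (9), this suffices.

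**The root.** In any stage $i\ge h$, when we reach the heavy edges at $u$, the pool contains exactly one colour for each of them. The image of $u$ is $1$. Send the edge of colour $c$ to its pad $\rho(c)$. This vertex is unlabelled, and it lies outside $Q$ because $c$ is not bad. All earlier heavy edges avoided it, so it is unused.

### 7.4 Ordinary edges

Put $C=C_i^{\rm ord}\cap B_i$, so that $|C|\ge t_i-\sqrt m$. Treat the first $|C|$ ordinary edges as requests at the images of their upper ends, and reject the other ordinary edges.

Fix deterministic rules for the choices in §§7.2–7.3. Those steps succeed whatever answers we give, provided that at most $2m\lambda^{-7}$ edges are rejected. So they define an opponent as in Lemma 9.

The upper end of an ordinary edge is light, so no vertex is requested more than $\Delta$ times. The embedded part of $T_i$ has at most two components, and its colours lie in $C_i\cup C_{i+1}$. Cutting a walk around each component into short segments gives $O(\lambda^{300})$ classes of pairwise close vertices.

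Thus Lemma 9 applies. We embed all ordinary edges with at most $m\lambda^{-7}+\sqrt m\le2m\lambda^{-7}$ rejections.

### 7.5 Leftover colours

Let $F$ be the set of unused colours of $C_i^{\rm ord}$. Once the ordinary edges are embedded, $|F|\le2m\lambda^{-7}$, and no vertex of $L'$ has been placed. If $F\ne\emptyset$, then $t_i>0$, so there are at least $s/3$ slots.

Suppose that we reach the edge entering $v\in L'$, with its upper end at $x$, and that $F$ is still nonempty. Sum (8) over $c\in F$. For some legal $y$, at least $r^2|F|/3$ colours $c\in F$ have $yc$ or $yc^{-1}$ free. Put $v$ at $y$, and use these colours and free vertices on as many slots at $v$ as possible. Embed its other slots as in §7.2.

In stage $k$, this step does not use two twins. Otherwise $f=a^2$ or $f^{-1}f'=a^2$, where $a\in X^\pm$ and $f,f'\in C_k^\pm$ have different colours. This contradicts (C3).

At each such vertex, either every slot receives a colour of $F$, or $|F|$ is multiplied by at most $1-\lambda^{-4}/3$. The second alternative occurs at most $4\lambda^5$ times before $F$ is empty, and so involves at most $4\lambda^5\Delta$ slots. Since
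$$s/3-4\lambda^5\Delta>2m\lambda^{-7},$$
all colours of $F$ are used. This completes stage $i$.

## 8. Absorbing the reservoir

After stage $k$, only the $\ell$ terminal edges remain, together with exactly $\ell$ colours of $X$. Assign these colours to the terminal edges arbitrarily. Every used vertex of $Q\setminus Q_0$ lies in $R_k$, and hence in the image of $T_k$.

**Cases A and B.** A terminal edge with upper end at $x$ and colour $c$ can end at either of the twins $xc$ and $xc^{-1}$. We never used both members of a twin pair, and the pairs are disjoint. So all terminal edges can be embedded.

**Case C.** Embed $T_*$ from the root downwards. Consider an edge of colour $c$ whose upper end is at $x$. Both $xc$ and $xc^{-1}$ lie in $Q$. Neither is the image of an earlier vertex of $T_*$, by (C3), since $c$ would occur exactly once in the resulting relation.

Suppose that both vertices were used. Then both would lie in the image of the tree $T_k$. They are distinct, so the path between them would express $c^2$ as a nonempty word in distinct colours of $(C_k\cup X)\setminus\{c\}$. Its length is at most $m_k=O((\log n)^{1/5})$, which contradicts (C3). So one of the two vertices is unused, and we choose it.

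This gives a rainbow copy of $T$ and proves Theorem 1. ∎
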